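\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Divergence of the Weyl series]{Resurgence and divergence of the Weyl series\\ of a convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weyl series, and with it the small-time expansion of the Dirichlet heat trace, diverges factorially for every plane domain bounded by an analytic curve of positive curvature. Divergence was conjectured by Berry and Howls in 1994. We show that the Borel transform of the series continues along the positive axis up to twice the minimal width of the domain, where it becomes infinite. For the disc and all nearby analytic domains we find the asymptotic form of the late coefficients, which confirms the conjectured rate of divergence. The proofs apply Howls' form of the method of steepest descents to families of inscribed polygons.
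\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega$ be a bounded plane domain with smooth boundary, and let $Z(\tau)$ be the trace of its Dirichlet heat semigroup. It is classical \cite{Gilkey} that $Z(\tau)\sim|\Omega|/(4\pi\tau)+\sum_{n\ge1}a_n\tau^{n/2-1}$ as $\tau\to0+$. Hence the regularised trace of the resolvent has the expansion
\begin{equation}\label{weyl}
g(s):=\int_0^{\infty}e^{-s^2\tau}\Big(Z(\tau)-\frac{|\Omega|}{4\pi\tau}\Big)d\tau\sim\sum_{n=1}^\infty\frac{c_n}{s^n},\qquad c_n=\Gamma\big(\tfrac n2\big)a_n,
\end{equation}
as $s\to+\infty$, which is called the Weyl series. Each $c_n$ is the integral over $\partial\Omega$ of a universal polynomial in the curvature $\kappa$ and its derivatives. For a simply connected domain the sequence begins
\[
c_1=-\tfrac18|\partial\Omega|,\qquad c_2=\tfrac16,\qquad c_3=\tfrac1{512}\oint\kappa^2 .
\]
Further terms were found by Stewartson and Waechter \cite{SW} and by Smith \cite{Smith}. Berry and Howls \cite{BH} computed many coefficients for the disc and for other curves, and put forward three conjectures.
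\begin{itemize}
\item[(a)] The $c_n$ diverge factorially, at a rate set by the shortest ``accessible'' real or complex periodic billiard orbit.
\item[(b)] If this orbit has two bounces, it is the saddle of the chord length that is met first when one climbs from the chords of length zero.
\item[(c)] The same orbit appears in the remainder of the optimally truncated series, and is switched on by an error function.
\end{itemize}
Their evidence was formal and numerical. Balls in higher dimensions were studied in the same spirit by Howls and Trasler \cite{HT}. On the rigorous side, van den Berg, Gilkey and Kirsten \cite{BGK} showed that heat trace and heat content coefficients can grow arbitrarily fast on smooth manifolds, and obtained upper bounds in analytic settings. We know of no earlier proof that \eqref{weyl} diverges for all domains of a general class, nor of a proof of a late-term formula, even for the disc.

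We use the idea by which Nemes \cite{Nemes}, following Howls \cite{Howls}, treated the incomplete gamma function. In a Laplace integral whose expansion comes from an endpoint, the exponent is taken as the new variable and the new integrand is written as a contour integral. The coefficients become integrals of negative powers of the exponent, and the contour is enlarged until it meets the saddles adjacent to the endpoint. We apply this to the multiple reflection expansion of Balian and Bloch \cite{BB} (see \cite{Zelditch} for its rigorous use in inverse problems). Its terms are integrals over inscribed polygons with arbitrarily many vertices. The new step is to arrange these polygons into one-parameter families along which \emph{every} side grows until the polygon spans half of the boundary. This locates the adjacent saddle, uniformly in the number of vertices.

By an \emph{oval} we mean a bounded convex domain whose boundary is real-analytic and has positive curvature. Let $\rho(\theta)$ be the radius of curvature at the point with outward normal $\nn(\theta)=(\cos\theta,\sin\theta)$, and let $w(\theta)$ be the width in the direction $\nn(\theta)$. A chord that realises the minimal width is normal to the boundary at both ends. It is therefore a two-bounce periodic orbit, of length
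\[
\ell=2\min_\theta w(\theta).
\]
Our first theorem concerns the Borel transform of \eqref{weyl},
\[
B(t)=\sum_{n=1}^\infty\frac{c_n}{(n-1)!}\,t^{n-1},
\]
whose radius of convergence we denote by $R$.

\begin{theorem}\label{thm1}
For every oval, $R>0$, the function $B$ continues analytically to a neighbourhood of the segment $[0,\ell)$, and $B(t)\to+\infty$ as $t\to\ell-0$. In particular,
\[
\frac1\ell\le\limsup_{n\to\infty}\Big(\frac{|c_n|}{n!}\Big)^{1/n}<\infty ,
\]
so the Weyl series diverges for every $s$, and the expansion of the heat trace diverges for every $\tau>0$.
\end{theorem}

Thus the heat invariants of an oval, although they are integrals of local quantities, determine its minimal width. The orbit of length $\ell$ is the saddle described in (b). It need not be the shortest periodic orbit. An oval with threefold symmetry that is close to an equilateral triangle has a triangular orbit of length about $\frac{\sqrt3}2\ell$, and by Theorem \ref{thm1} the function $B$ is regular at that length.

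Near the disc there is no singularity of modulus less than $\ell$, and we can give the late coefficients explicitly.

\begin{theorem}\label{thm2}
There is an absolute constant $\epsilon_0>0$ with the following property. If the function $\rho$ of an oval extends holomorphically to the strip $|\Im\theta|<3$ and satisfies $|\rho-1|\le\epsilon_0$ there, then
\begin{equation}\label{late}
c_n\sim\frac{\Gamma\big(n-\frac12\big)}{(2\pi)^{3/2}}\int_0^\pi\frac{\sqrt{\rho(\theta)\rho(\theta+\pi)}}{(2w(\theta))^{n-1}}\,d\theta
\end{equation}
as $n\to\infty$. In particular, $R=\ell$.
\end{theorem}

No non-degeneracy of the orbit is assumed. For the unit disc, \eqref{late} reads $c_n\sim\sqrt{2/\pi}\,\Gamma(n-\frac12)4^{-n}$. If the minimal width $w_0$ is attained on a single chord, with radii of curvature $\rho_1,\rho_2$ at its ends and $\rho_1+\rho_2>w_0$, then Laplace's method turns \eqref{late} into
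\[
c_n\sim\frac{(n-2)!}{2\pi\ell^{\,n-1}}\sqrt{\frac{w_0\rho_1\rho_2}{\rho_1+\rho_2-w_0}} .
\]

Call a closed polygon inscribed in $\partial\Omega$ \emph{local} if its vertices lie on an arc along which the normal turns by less than $\pi$. Let $\ell_*$ be the infimum of the perimeters of all other inscribed polygons. These cannot be translated into $\Omega$, while a closed curve of length $\lambda$ fits into a disc of radius $\lambda/4$. So $\ell_*$ is at least four times the inradius. Also $\ell_*\le\ell$, and hence $\ell_*=\ell$ for centrally symmetric ovals. (In general $\ell_*$ is the length of the shortest periodic orbit \cite{Bezdek}, but we shall not need this.)

\begin{theorem}\label{thm3}
For every oval and every $0<T<\ell_*$,
\[
g(s)=\int_0^Te^{-st}B(t)\,dt+\OO(e^{-Ts})
\]
as $s\to+\infty$. If also $T<R$, then $g(s)=\sum_{n\le Ts}c_ns^{-n}+\OO(e^{-Ts})$.
\end{theorem}

These theorems prove the factorial divergence in (a) for all ovals, and the whole of (a) and (b) near the disc. We do not treat non-convex domains, and we do not determine $R$ far from the disc, where complex orbits may dominate \cite{BH}. Towards (c) we obtain only the bound in Theorem \ref{thm3}, not the error function law.

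In Section \ref{section2} we derive a contour integral representation for $c_n$. Section \ref{section3} contains the proof of Theorem \ref{thm1}. The error bounds of Theorem \ref{thm3} are obtained in Section \ref{section4}, and the late coefficients are evaluated in Section \ref{section5}. Two elementary estimates are proved in Appendix \ref{appendixa}.

\section{A representation for the coefficients}\label{section2}

We write $c$ and $C$ for positive constants that may change from line to line. They may depend on the oval and on the chart introduced below, but never on the number of reflections.

Let $\gamma(\theta)$ be the boundary point with normal $\nn(\theta)$, so that $\gamma'=\rho\,\nn'$. For two boundary points put
\[
r=|\gamma(\theta')-\gamma(\theta)|,\qquad b(\theta,\theta')=\frac{\nn(\theta')\cdot(\gamma(\theta')-\gamma(\theta))}{r^2}.
\]
For $|\theta'-\theta|<2\pi$, the diagonal included, $r/|\theta'-\theta|$ and $b$ are positive real-analytic functions. We have $\gamma(\theta)-\gamma(\theta+\pi)=w\,\nn+w'\nn'$. Consequently $w+w''=\rho(\theta)+\rho(\theta+\pi)$, and the chord between two points with parallel tangents has length
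\begin{equation}\label{dd}
d(\theta)=\sqrt{w(\theta)^2+w'(\theta)^2},\qquad\text{with}\quad \min d=\tfrac12\ell .
\end{equation}

\subsection{Multiple reflections}
Let $G(z,z')=\frac1{2\pi}K_0(s|z-z'|)$, and let $G_\Omega$ be the Dirichlet Green function of $-\Delta+s^2$. Then $g(s)=\int_\Omega(G_\Omega-G)(z,z)\,dz$. We use five operators on $\partial\Omega$. Their kernels with respect to arc length have the form $(sr)^\varepsilon K_\varepsilon(sr)H(\theta,\theta')$, as follows:
\[
\begin{array}{c|ccccc}
 & N & W_1 & S & W_0 & P\\ \hline
\varepsilon & 1&1&0&0&0\\
2\pi H & 2b(\theta,\theta') & r^2b(\theta,\theta')b(\theta',\theta) & 1 & \cos(\theta-\theta') & r^2b(\theta,\theta')
\end{array}
\]
The kernel of $N$ is the double layer kernel $-2\partial_{\nn(z_2)}G(z_1,z_2)$, and the norm of $N$ on $C(\partial\Omega)$ is $\OO(1/s)$. For large $s$, solving the Dirichlet problem by a double layer potential (see, e.g., \cite{Kress}) gives
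\[
g(s)=-\Tr\big((1+N)^{-1}Q\big),\qquad Q(z_1,z_2)=-2\int_\Omega G(z_1,z)\,\partial_{\nn(z_2)}G(z,z_2)\,dz .
\]
Here $\Tr$ denotes the integral of a continuous kernel over the diagonal.

The derivative of $-2\partial_{\nn(z_2)}G(z,z_2)$ with respect to $s^2$ is
\[
\phi(z)=-\tfrac1{2\pi}K_0(s|z-z_2|)\,\nn(z_2)\cdot(z_2-z).
\]
It satisfies $(-\Delta+s^2)\phi=2\partial_{\nn(z_2)}G(\cdot,z_2)$. On the boundary, $\phi=-P(\cdot,z_2)$ and $\partial_\nn\phi=(W_0+W_1)(\cdot,z_2)$. Green's representation formula for $\phi$ at the boundary point $z_1$ therefore gives
\[
Q=S(W_0+W_1)+\tfrac12(1-N)P .
\]
From the table, $\Tr P=0$ and $\Tr(NP)=2\Tr(SW_1)$. Expanding $(1+N)^{-1}$, we find
\begin{equation}\label{words}
\begin{split}
g(s)={}&\Tr(SW_1)+\Tr(NSW_1)-\Tr(SW_0)+\Tr(NSW_0)\\
&-\sum_{j=2}^\infty(-1)^j\big(\Tr(N^jP)+\Tr(N^jSW_0)+\Tr(N^jSW_1)\big).
\end{split}
\end{equation}

We call the terms of \eqref{words} \emph{words}. Let $m\ge2$ be the number of letters in a word, and let $p$ be the number of its letters with $\varepsilon=1$. Always $m-2\le p\le m-1$, and there are at most three words of each length. The kernels of $SW_0$, $SW_1$ and $P$ are bounded uniformly for $s\ge1$. Hence a word is at most $C^ms^{2-m}$ in modulus, even if all its kernels are replaced by their moduli.

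A word is an integral over closed inscribed $m$-gons, with side lengths $r_1,\dots,r_m$. We insert
\[
K_\varepsilon(sr)=\int_1^\infty e^{-sru}\frac{u^\varepsilon\,du}{\sqrt{u^2-1}}\qquad(\varepsilon=0,1)
\]
for each side. The word then takes the form $s^p\int e^{-sL}d\mu$, where $L=\sum u_jr_j$ and the signed measure $\mu$ does not depend on $s$. Comparing with the same integral at a point $\sigma\in[1,s]$, we see that the part on which $L>T$ is at most
\begin{equation}\label{tail}
C^me^{-(s-\sigma)T}(s/\sigma)^p\sigma^{2-m}
\end{equation}
in modulus. If $T<\ell_*$, the remaining part involves only local polygons.

\subsection{Charts and shapes}
A \emph{chart} is a real-analytic function $\theta(\Theta,x,\xi)$ on a neighbourhood of $[0,\pi]\times\mathbb R\times[-\frac12,\frac12]$ that commutes with the shift of $x$ by $2\pi$ and satisfies
\[
\theta(0,x,\xi)=x,\qquad\theta(\Theta,x,\tfrac12)-\theta(\Theta,x,-\tfrac12)=\Theta,\qquad
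\Theta^{-1}\partial_\xi\theta>0,\qquad\partial_x\theta(\Theta,x,-\tfrac12)>0 .
\]
The simplest example is $\theta=x+\Theta\xi$.

Fix a chart. Almost every local polygon can be written uniquely as $\theta_j=\theta(\Theta,x,\xi_j)$, $j\in\mathbb Z/m\mathbb Z$, with $0<\Theta<\pi$ and $0\le x<2\pi$. Here one of the $\xi_j$ equals $-\frac12$, another equals $\frac12$, and the other $m-2$ lie in between. The Jacobian of this change of variables is
\[
J=\partial_x\theta(\Theta,x,-\tfrac12)\prod_{|\xi_j|<1/2}\partial_\xi\theta(\Theta,x,\xi_j).
\]
Put
\[
\delta_j=|\xi_{j+1}-\xi_j|,\qquad q_j(\Theta)=r_j/\delta_j,\qquad v_j=u_j\delta_j\ge\delta_j,\qquad V=\sum_j v_j .
\]
We call $\Sigma=(x,\xi,v)$ a \emph{shape}. The local polygons contribute to the word the amount
\begin{equation}\label{laplace}
s^p\int d\nu(\Sigma)\int_0^\pi e^{-sL(\Theta)}A(\Theta)\,d\Theta ,\qquad
d\nu=dx\,d\xi\prod_j\frac{v_j^{\varepsilon_j}\,dv_j}{\sqrt{v_j^2-\delta_j^2}},
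\end{equation}
where
\[
L(\Theta)=\sum_jv_jq_j(\Theta),\qquad A(\Theta)=\pm J\prod_j\rho(\theta_j)\,q_j(\Theta)^{\varepsilon_j}H_j(\theta_j,\theta_{j+1}),
\]
and the sign is that of the word in \eqref{words}.

Each $q_j/\Theta$ is a positive analytic function of $(\Theta,x,\xi_j,\xi_{j+1})$ on a compact set. So there is a complex neighbourhood $U$ of $[0,\pi]$, the same for all words and shapes, in which $L$ and $A$ are holomorphic and
\begin{equation}\label{basic}
|L'|+|L''|\le CV,\qquad|A|\le C^m|\Theta|^{m+p-2}.
\end{equation}
Moreover, $L(0)=0$ and $L(\Theta)\ge cV\Theta$ on $[0,\pi]$.

The two vertices with $\xi_j=\pm\frac12$ split the polygon into two chains. In each chain we call the side with the largest $\delta_j$ \emph{long}, and the other sides \emph{short}. A \emph{pattern} consists of a word, the labels of the two extreme vertices and the labels of the two long sides. There are at most $3m^4$ patterns of length $m$. Let $p'\le2$ be the number of long sides with $\varepsilon_j=1$. The distance of a shape from a chord traversed twice is measured by
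\[
E=\sum_{\text{short}}v_j+\sum_{\text{long}}(v_j-\delta_j).
\]
The $\delta_j$ in each chain add up to at least $1$. Hence $\max(2,E)\le V\le E+2$, and a long side has $\delta_j\ge\max(1/m,1-E)$.

Let $\nu_x$ be the measure $\nu$ with $x$ held fixed, restricted to one pattern. Put $d_x=d(\theta(\pi,x,\frac12))$. The next lemma is proved in Appendix \ref{appendixa}.

\begin{lemma}\label{lem}
\textup{(i)} For every pattern,
\[
\nu_x(E\le y)\le\frac{C^m}{(2m)!}\times\begin{cases}y^{m+p-p'-1}&\text{if } y\le1,\\ y^{m+p-3/2}&\text{if }y\ge1.\end{cases}
\]
In particular, $\int V^{1-m-p}d\nu_x\le C^m/(2m)!$.

\textup{(ii)} For every shape, $L(\pi)\ge2d_x+cE$.
\end{lemma}

\subsection{The contour integral}
We now treat the inner integral in \eqref{laplace} as in \cite{Howls,Nemes}. Since $L'(0)\ge cV$, the bounds \eqref{basic} show that $L$ is univalent on a fixed disc about the origin. Its inverse $\Theta(t)$ is defined for $|t|\le c$ and satisfies $|\Theta(t)|\le C|t|/V$. By the residue theorem,
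\[
F_\Sigma(t):=\frac{A(\Theta(t))}{L'(\Theta(t))}=\frac1{2\pi i}\oint\frac{A(\Theta)}{L(\Theta)-t}\,d\Theta ,\qquad\text{and}\qquad |F_\Sigma(t)|\le C^mV^{1-m-p}.
\]
By Lemma \ref{lem}(i), the function $F=\int F_\Sigma\,d\nu$ is holomorphic near $t=0$. It vanishes there to order at least $m+p-2\ge p$.

For small $T$, the part of the word on which $L\le T$ equals $s^p\int_0^Te^{-st}F(t)\,dt$. The rest is exponentially small, by \eqref{tail} with $\sigma=1$. The words longer than $M$ contribute $\OO(s^{1-M})$ in total. So we may apply Watson's lemma to each word and add the results, which proves the following.

\begin{proposition}\label{prop}
In any chart,
\begin{equation}\label{coeff}
c_n=\sum_{\substack{\textup{words}\\ m\le n+1}}(n+p-1)!\int d\nu(\Sigma)\,\frac1{2\pi i}\oint_{(0^+)}\frac{A(\Theta)}{L(\Theta)^{n+p}}\,d\Theta .
\end{equation}
Equivalently, as formal power series,
\begin{equation}\label{borel}
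B(t)=\sum_{\textup{words}}\int F_\Sigma^{(p)}(t)\,d\nu(\Sigma).
\end{equation}
\end{proposition}

The size of a pattern will turn out to depend on $m-p'$. Since $p'\le\min(2,m-1)$, we have $m-p'\ge2$ except in three cases:
\begin{itemize}
\item the word $SW_1$;
\item the word $NSW_1$, with $S$ short;
\item the word $N^2P$, with $P$ short.
\end{itemize}
In the third case the kernel of $P$ puts an extra factor $\delta_j^2\le E^2$ into $A$. In every estimate below this has the same effect as increasing $m-p'$ by $2$. We call the patterns in the first two cases \emph{principal}. For these, $A>0$ on $(0,\pi]$.

\section{Proof of the resurgence theorem}\label{section3}

\subsection{An expanding chart}
Let $\kappa=1/\rho$ and $\kappa_\pm=\kappa(X\pm\frac12\Theta)$. Consider the system
\[
\frac{dX}{d\Theta}=\frac{\kappa_+-\kappa_-}{2(\kappa_++\kappa_-)},\qquad
\frac{d\theta}{d\Theta}=\lambda\,\kappa(\theta)\sin(\theta-X),\qquad
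\lambda=\frac1{(\kappa_++\kappa_-)\sin\frac12\Theta}.
\]
With $\theta=X+\Theta Y$, the second equation becomes
\[
\Theta\frac{dY}{d\Theta}=\lambda\,\kappa(X+\Theta Y)\sin(\Theta Y)-\frac{dX}{d\Theta}-Y .
\]
The right-hand side is real-analytic in $(\Theta,X,Y)$ for $|\Theta|<2\pi$. It vanishes when $\Theta=0$, and also when $Y=\pm\frac12$. Thus $(X,Y)$ solves a regular analytic system for which $Y=\pm\frac12$ are invariant. The solution with initial value $(x,\xi)$ exists on $[0,\pi]$ and satisfies $|Y|\le\frac12$, $\partial_xX>0$ and $\partial_\xi Y>0$. It follows that $\theta=X+\Theta Y$ is a chart. We use this chart in the present section and the next.

The velocity of the point $\gamma(\theta)$ is
\[
\lambda\sin(\theta-X)\,\nn'(\theta)=\lambda\big(\cos(\theta-X)\,\nn(\theta)-\nn(X)\big).
\]
This is a multiple of the tangential part of a constant vector. We are therefore using, in reverse, the classical fact that the gradient flow of a linear function on a convex set is a contraction \cite{Brezis}. The constant vector drops out of the derivative of a side length, and we obtain
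\begin{equation}\label{expand}
q_j'=\lambda q_j\big(\cos(\theta_{j+1}-X)\,b(\theta_j,\theta_{j+1})+\cos(\theta_j-X)\,b(\theta_{j+1},\theta_j)\big).
\end{equation}
Since $|\theta_j-X|\le\frac12\Theta$ and $\lambda q_j\ge c$, this gives
\begin{equation}\label{mono}
L'(\Theta)\ge cV(\pi-\Theta)\qquad(0\le\Theta\le\pi).
\end{equation}

\subsection{Continuation of the Borel transform}
Fix $t_0\in[0,\ell)$ and a shape, and put
\[
\eta=L(\pi)-t_0,\qquad\eta_x=2d_x-t_0\ge\ell-t_0 .
\]
By Lemma \ref{lem}(ii), $\eta\ge\eta_x+cE>0$. So there is a unique $\Theta_0\in[0,\pi)$ with $L(\Theta_0)=t_0$, and $\Theta_0\le C/V$. Let $\Lambda=L'(\Theta_0)$. From \eqref{basic} and \eqref{mono},
\[
\eta\le(\pi-\Theta_0)\Lambda+CV(\pi-\Theta_0)^2\le C\Lambda^2/V .
\]

On a disc $|\Theta-\Theta_0|\le c\Lambda/V$, which lies in $U$, we have $|L'-\Lambda|\le\frac12\Lambda$. Hence $L$ is univalent on this disc, and its image contains a disc about $t_0$ of radius $c\Lambda^2/V\ge c\eta$. For $|t-t_0|\le c\min(\eta,1)$ the inverse satisfies
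\[
|\Theta(t)-\Theta_0|\le\frac{2|t-t_0|}{\Lambda}\le\frac CV .
\]
For the last inequality, note that $\eta\ge cV$ if $E\ge1$, and $V\le3$ if $E\le1$. Thus $F_\Sigma$ continues along $[0,\ell)$, and on this disc
\[
|F_\Sigma(t)|\le C^mV^{2-m-p}(V\eta)^{-1/2}.
\]
On the disc of half the radius, Cauchy's inequality gives, for $0\le j\le p$,
\begin{equation}\label{cauchy}
|F_\Sigma^{(j)}(t)|\le j!\,C^m\times\begin{cases}V^{1-m-p}&\text{if }E\ge1,\\(\eta_x+E)^{-j-1/2}&\text{if }E\le1.\end{cases}
\end{equation}

By Lemma \ref{lem}(i), it follows that
\begin{equation}\label{Fj}
\int|F_\Sigma^{(j)}(t)|\,d\nu\le\frac{j!\,C(t_0)^m}{(2m)!}
\end{equation}
in a disc about $t_0$ that does not depend on the word. Since $p<m$, the series \eqref{borel} converges uniformly in this disc. Taking $t_0=0$ shows that $R>0$. Letting $t_0$ vary gives the continuation of $B$ along $[0,\ell)$.

\subsection{The singularity}
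From now on $t=t_0$ is real, and all constants are independent of $t$. We integrate \eqref{cauchy}, with $j=p$, by parts in $E$ and use Lemma \ref{lem}(i). For any pattern this gives
\[
\int|F_\Sigma^{(p)}(t)|\,d\nu_x\le\frac{p!\,C^m}{(2m)!}\Big(1+\int_0^1(\eta_x+y)^{m-p'-5/2}dy\Big).
\]
When $m-p'\ge2$, the last integral is at most $C^m$. So the non-principal patterns together contribute $\OO(1)$ to $B(t)$. By \eqref{cauchy}, the principal shapes with $E>E_0$ also contribute $\OO(1)$, for any fixed $E_0>0$.

Consider a principal shape with $E\le E_0$. Let $D(\Theta)$ be the length of the chord from $\xi=-\frac12$ to $\xi=\frac12$. Then $L=2D+\OO(E)$ in $U$. For this chord both cosines in \eqref{expand} equal $\cos\frac12\Theta$, so $D'(\pi)=0$ and $D''(\pi)\le-c$. If $E_0$ is small, $L$ therefore has a non-degenerate maximum at a point $\Theta_c=\pi+\OO(E)$. This is the adjacent saddle. By \eqref{mono} we have $\Theta_c\ge\pi$, and the critical value is $t_c=2d_x+\OO(E)$.

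Near the saddle, $\Theta(t)$ is a holomorphic function of $\zeta=\sqrt{t_c-t}$ in a fixed disc. Hence
\[
F_\Sigma(t)=\frac{f(\zeta)}{\zeta},\qquad f(0)=\frac{A(\Theta_c)}{\sqrt{2|L''(\Theta_c)|}}\ge c,
\]
where $f$ is holomorphic and uniformly bounded. Differentiating, we find a fixed $\zeta_1>0$ such that $F_\Sigma^{(p)}(t)\ge c\,\zeta^{-2p-1}$ for $\zeta\le\zeta_1$. Note that $\zeta^2\le C(\eta_x+E)$. So if $\zeta>\zeta_1$, then $\eta_x+E\ge c$, and $F_\Sigma^{(p)}(t)$ is bounded by \eqref{cauchy}. In both cases
\[
F_\Sigma^{(p)}(t)\ge c\,(\eta_x+E)^{-p-1/2}-C .
\]

The contribution of $NSW_1$ is therefore bounded from below. For $SW_1$ we have $p=1$, and $\nu_x(E\le y)\ge cy$ when $y\le1$. Keeping only the shapes with $E\le\min(\eta_x,E_0)$ in the positive term, we obtain
\[
B(t)\ge c\int_0^{2\pi}\frac{dx}{\sqrt{2d_x-t}}-C .
\]
By \eqref{dd}, the function $2d_x-\ell$ is smooth and non-negative, and it has a zero. Hence the integral tends to $+\infty$ as $t\to\ell-0$. This completes the proof of Theorem \ref{thm1}.

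\section{Error bounds}\label{section4}

We now prove Theorem \ref{thm3}. Choose $T'$ with $T<T'<\ell_*$. Apply \eqref{tail} at the level $T'$, with $\sigma$ a large multiple of $\sqrt s$. The bounds then form a convergent geometric series in $m$. So the parts of all the words on which $L>T'$ add up to $\OO(e^{-T's+C\sqrt s})$.

By \eqref{mono}, the remaining part of a word is
\[
s^p\int_0^{T'}e^{-st}F(t)\,dt=\int_0^{T'}e^{-st}F^{(p)}(t)\,dt-e^{-T's}\sum_{j=0}^{p-1}s^{p-1-j}F^{(j)}(T').
\]
By \eqref{Fj}, the boundary terms of all the words add up to at most
\[
e^{-T's}\sum_m\frac{C^m(s+m)^m}{(2m)!}=\OO\big(e^{-T's+C\sqrt s}\big),
\]
where $C$ may now depend on $T'$. By \eqref{borel}, the integrals add up to $\int_0^{T'}e^{-st}B(t)\,dt$. Since $B$ is bounded on $[T,T']$, the first assertion follows.

For the second, let $T<T_1<R$ and $M=\lfloor Ts\rfloor$. Then $|c_n|/(n-1)!=\OO(T_1^{-n})$. The terms of $B$ with $n>M$ therefore contribute
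\[
\OO\Big(\int_0^Te^{-st}(t/T_1)^Mdt\Big)=\OO(e^{-M}).
\]
For $n\le M$ we have $s-(n-1)/T\ge1/T$, and hence $\int_T^\infty e^{-st}t^{n-1}dt\le T^ne^{-Ts}$. Extending the integrals of the first $M$ terms to infinity thus costs $\OO(e^{-Ts})$, which completes the proof.

\section{Asymptotics for the late coefficients}\label{section5}

In this section we prove Theorem \ref{thm2}. We use \eqref{coeff} with the chart $\theta=x+\Theta\xi$. The constants $c$ and $C$ are now absolute, provided that $\epsilon_0$ is small enough.

\subsection{The adjacent contours}
For the unit circle, $q_j=(2/\delta_j)\sin\frac12\delta_j\Theta$, and $q_j/\Theta$ has no zeros in the strip $|\Re\Theta|\le4$. Under our hypothesis on $\rho$, the functions $q_j$ and $A$ are therefore holomorphic in the rectangle $|\Re\Theta|\le4$, $|\Im\Theta|\le5$. There $|A|\le C^m$ and
\[
\frac{q_j(\Theta)}\Theta=\int_0^1\cos\big(\tfrac12u\delta_j\Theta\big)\,du+\OO(\epsilon_0).
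\]
When $|\Re\Theta|\le\pi$, the real part of the integral is at least $2/\pi$. Thus $|L|\ge(2/\pi-C\epsilon_0)V|\Theta|$. We may consequently expand the contour in \eqref{coeff} to the boundary of the rectangle $|\Re\Theta|\le\pi$, $|\Im\Theta|\le4$.

On the horizontal sides $|L|\ge\frac52V$. Since $2d_x=4+\OO(\epsilon_0)$, this gives
\begin{equation}\label{horizontal}
|L|\ge2d_x\big(1+c(1+E)\big).
\end{equation}
On the right-hand side $\Theta=\pi+iy$, we claim that
\begin{equation}\label{vertical}
\Re L(\pi+iy)\ge2d_x\big(1+c(E+y^2)\big).
\end{equation}
Indeed, $\Re q_j(\pi+iy)$ is even in $y$, so Cauchy's inequality gives
\[
\Re q_j(\pi+iy)-q_j(\pi)=\frac2{\delta_j}\sin\frac{\pi\delta_j}2\Big(\cosh\frac{\delta_jy}2-1\Big)+\OO(\epsilon_0y^2)\ge\big(\tfrac14\delta_j^2-C\epsilon_0\big)y^2 .
\]
If $E\le\frac12$, the long sides have $v_j\ge\delta_j\ge\frac12$, and $V\le\frac52$. Then $\Re L\ge L(\pi)+cy^2$. If $E\ge\frac12$, then $\Re L\ge L(\pi)-C\epsilon_0E$ and $y^2\le32E$. In both cases \eqref{vertical} follows from Lemma \ref{lem}(ii).

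The substitution $(\Theta,\xi)\mapsto(-\Theta,-\xi)$ fixes the polygon. It changes the sign of $L$ and multiplies $A$ by $(-1)^{m+p}$. After integration over the shapes, the left-hand side of the rectangle therefore contributes $(-1)^{m+n+1}$ times as much as the right-hand side. So the vertical sides contribute to \eqref{coeff} only when $m+n$ is odd.

\subsection{The non-principal patterns}
Put $I_n=\int_0^{2\pi}(2w(\theta))^{-n}d\theta$, and recall that $d\ge w$.

Inequality \eqref{horizontal} holds on the horizontal sides, and also on the vertical sides when $E\ge1$. For $m\le n+1$ it implies
\[
|L|^{-n-p}\le C^m(2d_x)^{-n}(1+c)^{-n}V^{1-m-p}.
\]
By Lemma \ref{lem}(i), these parts of \eqref{coeff} add up to at most
\[
(n-1)!\,I_n(1+c)^{-n}\sum_m\frac{(Cn)^m}{(2m)!}=\OO\big((n-1)!\,I_ne^{-cn}\big).
\]

On the vertical sides with $E\le1$, \eqref{vertical} gives
\begin{equation}\label{majorant}
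|L|^{-n-p}\le(2d_x)^{-n}e^{-c(n+p)(E+y^2)}.
\end{equation}
By Lemma \ref{lem}(i), the contribution of a pattern is then at most
\[
C^m(n+p-1)!\,(n+p)^{-(m+p-p'-1/2)}I_n\le C^m(n-1)!\,n^{1/2-(m-p')}I_n .
\]
The non-principal patterns have, in effect, $m-p'\ge\max(2,m-2)$. Their sum is $\OO((n-1)!\,n^{-3/2}I_n)$. This is smaller than the right-hand side of \eqref{late} by a factor $\OO(1/n)$.

\subsection{The principal patterns}
By the parity rule, $SW_1$ contributes for odd $n$ and $NSW_1$ for even $n$. In each case the contribution is twice that of the side $\Theta=\pi+iy$.

Write $\theta=x+\frac12\pi$, $\rho_1=\rho(\theta)$, $\rho_2=\rho(\theta+\pi)$, $w_0=\frac12\ell$ and $D(\Theta)=|\gamma(x+\frac12\Theta)-\gamma(x-\frac12\Theta)|$. Direct differentiation gives
\begin{equation}\label{D}
D(\pi)=d(\theta),\qquad D'(\pi)=\frac{(\rho_1-\rho_2)w'}{2d},\qquad D''(\pi)=-k+\OO(w'),
\end{equation}
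where
\[
k=\frac{\rho_1+\rho_2}4-\frac{(\rho_1-\rho_2)^2}{4w}=\frac12+\OO(\epsilon_0).
\]

We rescale the variables of integration as follows.
\begin{itemize}
\item If $w$ is not constant, then by \eqref{majorant} only neighbourhoods of its finitely many minimum points matter. If $w-w_0$ vanishes to order $2h$ at such a point $\theta_*$, we measure $\theta-\theta_*$ in units of $n^{-1/(2h)}$. If $w$ is constant, we do not rescale $\theta$.
\item We measure $y$ in units of $n^{-1/2}$.
\item We measure in units of $1/n$ the excesses $y_1,y_2$, that is, the values of $v_j-\delta_j$ for the long sides. We do the same for the variables $\delta\le v$ of the short side, if there is one.
\end{itemize}
The bound \eqref{majorant} provides an integrable majorant, so we may pass to the limit under the integral sign.

On these scales $w'=\OO(n^{-1/2})$, so the long sides are almost normal to the boundary. Hence $b=1/w+o(1)$ on the long sides, and moving an end of a long side by $\OO(1/n)$ changes its length by $o(1/n)$. Let $\rho_3\in\{\rho_1,\rho_2\}$ be the radius of curvature at the end where the short side lies. Then
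\[
L=2D(\pi+iy)+w(y_1+y_2)+\pi\rho_3v+o(1/n),
\]
where the term with $v$ is absent for $SW_1$. The amplitude is
\[
A\sim\frac{\rho_1\rho_2w}{4\pi^2}\quad\text{for }SW_1,\qquad A\sim\frac{\rho_1\rho_2\rho_3w}{4\pi^2}\quad\text{for }NSW_1 .
\]
Each long side and the short side produce, respectively, the factors
\[
\int_0^\infty\frac{e^{-ny_j/2}}{\sqrt{2y_j}}\,dy_j=\sqrt{\frac\pi n},\qquad
\int_0^\infty\!\int_0^v\frac{e^{-n\pi\rho_3v/(2w)}}{\sqrt{v^2-\delta^2}}\,d\delta\,dv=\frac w{n\rho_3}.
\]
The word $SW_1$ has two principal patterns and $p=1$. The word $NSW_1$ has four principal patterns and $p=2$. Taking into account the factor $(n+p-1)!\,(2w)^{-p}$, we find that both words give the same leading term. For either parity of $n$ it is
\begin{equation}\label{main}
\frac{(n-1)!}{4\pi^2}\int_0^{2\pi}\rho_1\rho_2\int_{-4}^4\big(2D(\pi+iy)\big)^{-n}dy\,d\theta .
\end{equation}

It remains to evaluate \eqref{main}. By \eqref{dd} and \eqref{D},
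\[
\log\frac{D(\pi+iy)}w=\frac{w'^2}{2w^2}+\frac{i(\rho_1-\rho_2)w'y}{2w^2}+\frac{ky^2}{2w}+o(1/n).
\]
So the inner integral is asymptotic to
\[
(2w)^{-n}\sqrt{\frac{2\pi w}{nk}}\exp\Big(-\frac{n(\rho_1+\rho_2)w'^2}{8kw^2}\Big).
\]
If $w$ is constant or $h\ge2$, then $nw'^2\to0$. In that case $w''=0$ at the minimum, so $\rho_1+\rho_2=w$ and $k=\rho_1\rho_2/w$ there.

If $h=1$, then $w'^2=2w''(\theta_*)(w-w_0)+o(1/n)$. The last exponential then multiplies the exponent $-n(w-w_0)/w_0$, which comes from $(2w)^{-n}$, by
\[
1+\frac{(\rho_1+\rho_2)w''}{4kw}=\frac{(\rho_1+\rho_2)^2-(\rho_1-\rho_2)^2}{4kw}=\frac{\rho_1\rho_2}{kw},
\]
evaluated at $\theta_*$. The Gaussian integral over $\theta$ is divided by the square root of this number.

In every case, therefore, we may drop the exponential and replace $k$ by $\rho_1\rho_2/w$. The expression \eqref{main} is asymptotic to
\[
\frac{(n-1)!}{(2\pi)^{3/2}\sqrt n}\int_0^{2\pi}\sqrt{\rho_1\rho_2}\;w\,(2w)^{-n}d\theta .
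\]
The integrand has period $\pi$, and $(n-1)!/\sqrt n\sim\Gamma(n-\frac12)$. This proves \eqref{late}.

\appendix

\section{Two auxiliary estimates}\label{appendixa}

Here we prove Lemma \ref{lem}.

\subsection*{Part (i)}
Instead of the $m-2$ free coordinates $\xi_j$, we use the signed increments $\xi_{j+1}-\xi_j$ along the $m-2$ short sides. The Jacobian has modulus one. These increments determine $\delta_j\in[1/m,1]$ for the two long sides.

For a long side, the mass of the set $v_j-\delta_j\le y$ is $\sqrt{y^2+2\delta_jy}$ if $\varepsilon_j=1$, and $\operatorname{arccosh}(1+y/\delta_j)$ if $\varepsilon_j=0$. In both cases it is at most $Cm\,y^{1/2}$ for $y\le1$, and at most $Cm\,y^{\varepsilon_j+1/4}$ for $y\ge1$.

For a short side,
\[
\int_{-v}^{v}\frac{v^\varepsilon\,d\delta}{\sqrt{v^2-\delta^2}}=\pi v^\varepsilon .
\]
By Dirichlet's integral, the set $\sum_{\text{short}}v_j\le y$ therefore has mass at most $\pi^{m-2}y^h/h!$, where $h=m-2+p-p'$. Since $h\ge2m-6$, we have $1/h!\le C^m/(2m)!$. Multiplying the three bounds gives the stated estimate for $\nu_x(E\le y)$. The bound for $\int V^{1-m-p}d\nu_x$ follows from $V\ge\max(2,E)$, by summing over dyadic ranges of $E$.

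\subsection*{Part (ii)}
At $\Theta=\pi$ we have $c\le q_j\le C$ and
\[
L(\pi)=\sum_jr_j+\sum_j(v_j-\delta_j)q_j .
\]
It is therefore enough to show that the length of each chain exceeds $d_x$ by at least $c\sum\delta_j$, where the sum runs over the short sides of that chain. This excess equals $\sum r_j(1-\cos\psi_j)$, summed over the whole chain. Here $\psi_j$ is the angle between the $j$th directed side and the directed chord from the start of the chain to its end. This chord meets the boundary at angles bounded away from $0$ and $\pi$.

Fix a small $\beta>0$, and suppose first that every vertex of the chain has $|\xi_j|\ge\frac12-\beta$. Then there are three kinds of side.
\begin{itemize}
\item A side with both ends near the same end of the chord is almost tangent to the boundary, so $1-\cos\psi_j\ge c$.
\item A side that crosses backwards, from the end of the chord to its start, has $\cos\psi_j\le0$ and $r_j\ge c$.
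\item The sides that cross forwards outnumber those that cross backwards by exactly one.
\end{itemize}
The long side is a crossing side. So the sum of $\delta_j$ over the short sides is at most the sum over the sides of the first kind, plus twice the number of backward crossings. This is at most $C$ times the excess.

Suppose next that some vertex has $|\xi_j|<\frac12-\beta$. By strict convexity its distance from the chord is at least $c$, so the excess is at least $c$. The excess is also at least $c\sum\delta_j-d_x$, where the sum runs over the whole chain. A convex combination of these two bounds gives the claim.

All the constants above depend only on the chart and on upper and lower bounds for $\rho$. In particular, they are uniform in the setting of Section \ref{section5}.

\end{document}
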